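\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\E}{\mathbb E}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Ent}{\operatorname{Ent}}
\numberwithin{equation}{section}

\begin{document}
\title{Stable exponential mixing and positive entropy\\ for infinite Hamiltonian circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that mixing of dual-symplectic circuits is structurally stable. If a dual-symplectic gate satisfies a bracket condition, then every $C^1$-close volume-preserving gate generates an infinite deterministic lattice system whose correlations decay exponentially in all space-time directions. No uniform hyperbolicity is assumed. The proof shows that a spectral gap for the two-point motion along a light ray forces the edge of every observable to move outwards. We then turn to gates with a small coupling constant $\eps$. For an open set of interaction Hamiltonians, the system mixes at rate $c\eps^2$ for all small $\eps>0$, and this order is sharp. For an open and dense set of interactions, its space-time entropy is at least $c\eps^2$. The results apply to coupled standard maps with any kick strength, and hence to real-analytic lattices arbitrarily close to an integrable one.
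\end{abstract}

\section{Introduction}
Let $M$ be a closed connected symplectic manifold with normalized Liouville measure $m$. A \emph{gate} is a $C^1$ diffeomorphism $\Phi$ of $M\times M$ that preserves $m\otimes m$. We study the infinite brickwork circuit
\begin{equation}\label{eq:circuit}
\left\{
\begin{aligned}
&(a_{i,j+1},b_{i+1,j})=\Phi(a_{i,j},b_{i,j}),\qquad (i,j)\in\mathbb Z^2,\\
&(a_{-k,k},b_{-k,k})_{k\in\mathbb Z}\ \text{ independent, with law } m\otimes m .
\end{aligned}\right.
\end{equation}
The $i$th right-moving particle meets the $j$th left-moving particle at time $i+j$ and position $j-i$, and their internal states are then $a_{i,j}$ and $b_{i,j}$. Only the initial data are random. Every time slice has the same product law, so translations of $\mathbb Z^2$ preserve the law of the solution. We also study the weakly coupled gates
\begin{equation}\label{eq:weak}
\Phi=(S\times\widetilde S)\circ\Gamma_H^{\eps},
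\end{equation}
where $S,\widetilde S$ are smooth symplectic diffeomorphisms of $M$, and $\Gamma_H^\eps$ is the time-$\eps$ flow of a Hamiltonian $H\in C^\infty(M\times M)$.

Whether an infinite Hamiltonian system in equilibrium is mixing is a basic question of statistical mechanics \cite{LP}. The classical examples, such as the ideal gas, hard rods and the harmonic crystal \cite{LL}, are exactly solvable, and they mix because disturbances escape to infinity. Goldstein \cite{Go} proposed the group of space-time translations, and its entropy, as a sharper test. This entropy is positive for the Lorentz gas \cite{Go} and for dilute hard spheres \cite{SC}. Exponential space-time mixing that survives perturbation is known for weakly coupled lattices of uniformly expanding or Anosov maps \cite{BS,BK,BFG}. Without uniform hyperbolicity even positivity of entropy is difficult. For a single standard map with a large parameter it was announced only in 2026 \cite{OA}, and near integrability extensive chaos in lattices has been studied mainly by numerical experiments \cite{MF}.

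Space-time duality provides solvable models of a different kind. In dual-unitary quantum circuits \cite{BKP}, correlations vanish inside the light cone. Christopoulos, De Luca, Kovrizhin and Prosen \cite{CDKP} and Lakshminarayan \cite{La} introduced the classical counterparts, and \cite{La} exhibits decay of one-particle correlations for a circuit of coupled standard maps at arbitrarily small coupling. Duality is an exact identity, however, and a generic perturbation destroys it. Kos, Bertini and Prosen \cite{KBP} asked whether ergodicity of dual circuits is structurally stable, as it is for the cat map. Their rigorous results concern noisy circuits in which a vanishing fraction of the gates is perturbed. Operator spreading under perturbation is analysed in \cite{RMC}. We know of no earlier stability theorem for a fixed perturbation of all the gates outside the uniformly hyperbolic case.

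This paper answers the classical version of that question affirmatively, under a bracket condition on the unperturbed gate (Theorem~\ref{thm:stable}). For \eqref{eq:weak} we obtain mixing at rate $c\eps^2$ for an open set of $H$ (Theorem~\ref{thm:weak}), and entropy at least $c\eps^2$ for an open and dense set of $H$ (Theorem~\ref{thm:entropy}). The quantum question is not addressed.

The argument runs as follows. A right-moving particle meets a stream of independent left-movers, so its state follows a random dynamical system with transfer operators $L_b$. Write
\[
L_b1=1+\rho_b,\qquad \int\rho_b\,dm=0 .
\]
Duality means that $\rho_b=0$, and then the left edge of an observable moves outwards at the speed of light. We keep the constant mode exactly and estimate only the effect of $\rho_b$, which lets the edge fall back. The chaotic motion along the ray sends $\rho_b$ to small scales, so a fall of length $n$ has amplitude $O(\|\rho\|\theta^n)$ with $\theta<1$. This bound holds whatever the observable does at other sites. Summation by parts turns it into a random-walk inequality for the edge, with an outward drift. Tracking the edge of an observable is an idea from the theory of operator spreading \cite{NVH,KRPS}.

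Section 2 proves the stability theorem. Section 3 treats weak coupling, section 4 applies the results to standard maps, and section 5 concludes.

All functions are real, and $\|\cdot\|$ is the $L^2$ norm or the corresponding operator norm. The subspace of functions with mean zero is $L_0^2$. A \emph{local observable} is a smooth function $\phi$ of the initial data with $|k|\le R$, for some $R$. Its translate by $(i,j)$ is $\phi_{i,j}$. The circuit is \emph{exponentially mixing with rate $\gamma>0$} if, for all local observables $\phi,\psi$,
\begin{equation}\label{eq:mix}
|\Cov(\phi,\psi_{i,j})|\le C_{\phi,\psi}\,e^{-\gamma|i+j|},\qquad (i,j)\in\mathbb Z^2 .
\end{equation}
The covariance vanishes when $|j-i|>|i+j|+4R$. Thus \eqref{eq:mix} gives exponential decay in every direction, light rays included. By density, the time evolution is then mixing on $L^2$, and in particular ergodic.

\section{Exponential mixing for perturbed dual circuits}

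\subsection{The light-ray maps}
Let $f_b(a)$ be the first component of $\Phi(a,b)$, so that $a_{i,j+1}=f_{b_{i,j}}(a_{i,j})$. For a word $w=(b_1,\dots,b_\ell)\in M^\ell$ put $f_w=f_{b_\ell}\circ\dots\circ f_{b_1}$. The \emph{mirror gate} is $\Phi$ conjugated by the swap $(a,b)\mapsto(b,a)$. Passing to it exchanges $a$ with $b$ and $i$ with $j$ in \eqref{eq:circuit}.

We call $\Phi$ \emph{dual} if every $f_b$ is a diffeomorphism preserving $m$, and the same holds for the mirror gate. The dual-symplectic gates of \cite{CDKP} satisfy this Jacobian condition; the gate there is our $\Phi$ followed by the swap.

A set of smooth vector fields on $M$ is \emph{generating} if the $C^\infty$ closure of the Lie algebra it generates contains all Hamiltonian vector fields. For a smooth dual gate we consider the bracket condition
\[
{\rm(A)}\qquad \text{for some $\ell$, the set }\ \big\{(Df_w)^{-1}\partial_wf_w\cdot v:\ w\in M^\ell,\ v\in T_wM^\ell\big\}\ \text{ is generating.}
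\]

\begin{theorem}\label{thm:stable}
Let $\Phi_0$ be a smooth dual gate such that $\Phi_0$ and its mirror satisfy (A). Then there are $\gamma>0$ and a $C^1$ neighbourhood of $\Phi_0$ in which every gate is exponentially mixing with rate $\gamma$.
\end{theorem}

\begin{remark}
Some hypothesis is needed: the identity gate is dual, and its correlations along light rays do not decay. Condition (A) fails when all $f_b$ are isometries, as in the Ising swap model of \cite{CDKP}, and we make no claim for that case.
\end{remark}

We deduce Theorem~\ref{thm:stable} from a criterion that does not refer to an unperturbed gate. Suppose that all $f_b$ are diffeomorphisms, and let $J_b$ be the Jacobian of $f_b$ with respect to $m$. Put
\begin{gather*}
L_bu=(u/J_b)\circ f_b^{-1},\qquad \rho_b=L_b1-1,\\
\delta^2=\int\|\rho_b\|^2\,dm(b),\qquad \cT=\int L_b\otimes L_b\,dm(b).
\end{gather*}
Then $\cT$ is the transfer operator of the two-point motion, and it preserves $L^2_0(M\times M)$.

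\begin{theorem}\label{thm:crit}
Suppose that, for some $\theta\in[\frac12,1)$,
\begin{equation}\label{eq:crit}
\|\cT^n\|_{L^2_0(M\times M)}\le4\theta^{2n}\quad(n\ge0),\qquad \delta\le\frac{1-\theta}{10}.
\end{equation}
Then for local observables $\phi,\psi$,
\[
|\Cov(\phi,\psi_{i,j})|\le C\,\theta^{3(i+j)/32}\qquad\text{whenever } i+j\ge0,\ j\ge i,
\]
where $C$ depends only on $\phi$ and $\psi$.
\end{theorem}

\subsection{Motion of the edge of an observable}
Let $\cF_{i,j}$ be generated by the variables to the right of $a_{i,j}$ in its time slice:
\[
\cF_{i,j}=\sigma\big(b_{i,j};\ a_{i-k,j+k},\,b_{i-k,j+k},\ k\ge1\big).
\]

\begin{lemma}\label{lem:filt}
(Filtration) We have
\[
\cF_{i+1,j}=\cF_{i,j}\vee\sigma(a_{i,j}),\qquad \cF_{i,j}=\cF_{i,j+1}\vee\sigma(b_{i,j}).
\]
In each identity the two $\sigma$-algebras on the right are independent.
\end{lemma}
\begin{proof}
The generators of $\cF_{i+1,j}$ are the outputs of the gates at $(i-k,j+k)$ with $k\ge0$. The generators of $\cF_{i,j+1}$ are the outputs of those with $k\ge1$. Since $\Phi$ is bijective, outputs may be replaced by inputs. The inputs lie in one time slice, so they are independent.
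\end{proof}

Let $E_{i,j}$ be the conditional expectation on $\cF_{i,j}$. By Lemma~\ref{lem:filt},
\[
A_{i,j}=E_{i+1,j}-E_{i,j},\qquad B_{i,j}=E_{i,j}-E_{i,j+1}
\]
are orthogonal projections. They select the parts of an observable whose leftmost variable is $a_{i,j}$ and $b_{i,j}$, respectively.

\begin{lemma}\label{lem:fall}
(Backward jumps) Assume \eqref{eq:crit}, and let $\phi$ be a local observable depending on $|k|\le R$. There are finite numbers $s_i\ge0$, depending only on $\phi$ and vanishing for $|i|>R$, such that for $i+j\ge0$
\begin{equation}\label{eq:fall}
\|A_{i,j}\phi\|\le2\delta\sum_{n\ge0}\theta^n\|B_{i,j-1-n}\phi\|+2s_i\theta^{i+j}.
\end{equation}
\end{lemma}
\begin{proof}
For $g\in L^2(M)$ and $u\in L^2_0(M)$, the first part of \eqref{eq:crit} gives
\begin{equation}\label{eq:two}
\int_{M^n}\langle g,L_{b_1}\cdots L_{b_n}u\rangle^2\,dm^{\otimes n}
=\langle g\otimes g,\cT^n(u\otimes u)\rangle\le4\theta^{2n}\|g\|^2\|u\|^2 .
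\end{equation}
Let $\xi$ be a unit vector in the range of $A_{i,j}$. Write $\xi=g_\omega(a_{i,j})$, where $\omega$ stands for the generators of $\cF_{i,j}$. Since $E_{i,j}\xi=0$ and $\xi$ is $\cF_{i+1,-i}$-measurable, telescoping gives $\xi=A_{i,-i}\xi+\sum_{l=-i}^{j-1}B_{i,l}\xi$. Hence
\begin{equation}\label{eq:split}
\langle\xi,\phi\rangle=\langle\xi,A_{i,-i}\phi\rangle+\sum_{l=-i}^{j-1}\langle B_{i,l}\xi,B_{i,l}\phi\rangle .
\end{equation}

Abbreviate $b_l=b_{i,l}$. For $l\le j$ we have $a_{i,j}=f_{b_{j-1}}\circ\dots\circ f_{b_l}(a_{i,l})$. By Lemma~\ref{lem:filt}, the variables $\omega,b_{j-1},\dots,b_l,a_{i,l}$ are independent, and all but the last generate $\cF_{i,l}$. Therefore
\begin{equation}\label{eq:cond}
E_{i,l}\big[\xi\,u(a_{i,l})\big]=\langle g_\omega,L_{b_{j-1}}\cdots L_{b_l}u\rangle,\qquad u\in L^2(M).
\end{equation}
Taking $u=1$ for $l$ and for $l+1$, we find
\[
B_{i,l}\xi=\langle g_\omega,L_{b_{j-1}}\cdots L_{b_{l+1}}\rho_{b_l}\rangle\qquad(l<j).
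\]
We apply \eqref{eq:two} with $\omega$ and $b_l$ fixed, and then average over them. This gives $\|B_{i,l}\xi\|\le2\delta\theta^{j-1-l}$, which bounds the sum in \eqref{eq:split}.

For the remaining term, let $e_0=1,e_1,e_2,\dots$ be an orthonormal basis of Laplace eigenfunctions for a Riemannian metric with volume $m$. Then
\[
A_{i,-i}\phi=\sum_{r\ge1}e_r(a_{i,-i})\,\chi_r,\qquad \chi_r=E_{i,-i}\big[\phi\,e_r(a_{i,-i})\big].
\]
Put $s_i=\sum_{r\ge1}\|\chi_r\|$. This is finite by the smoothness of $\phi$ and Weyl's law. It involves only the initial data, and it is zero for $|i|>R$. By \eqref{eq:cond} and \eqref{eq:two},
\[
|\langle\xi,e_r(a_{i,-i})\chi_r\rangle|\le\|\chi_r\|\,\big\|E_{i,-i}[\xi\,e_r(a_{i,-i})]\big\|\le2\theta^{i+j}\|\chi_r\|.
\]
Summing over $r$ and taking the supremum over $\xi$ proves \eqref{eq:fall}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
Assume that $\E\phi=0$ and that $\phi,\psi$ depend on $|k|\le R$. Put $\mu_{i,j}=\|E_{i,j}\phi\|^2$. Then
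\[
\mu_{i+1,j}=\mu_{i,j}+\|A_{i,j}\phi\|^2,\qquad \|B_{i,l}\phi\|^2=\mu_{i,l}-\mu_{i,l+1}.
\]
Set $p=8\delta^2/(1-\theta)$, so that $p\le2(1-\theta)/25$. Square \eqref{eq:fall}, use the Cauchy--Schwarz inequality and sum by parts. For $i+j\ge0$ this yields
\begin{align}
\mu_{i+1,j}&\le\mu_{i,j}+p\sum_{n\ge0}\theta^n(\mu_{i,j-1-n}-\mu_{i,j-n})+8s_i^2\theta^{2(i+j)}\nonumber\\
&=(1-p)\mu_{i,j}+p(1-\theta)\sum_{n\ge1}\theta^{n-1}\mu_{i,j-n}+8s_i^2\theta^{2(i+j)}.\label{eq:walk}
\end{align}
All the coefficients in \eqref{eq:walk} are nonnegative.

Let $q=\theta^{1/2}$, and define
\[
C_{-R-1}=q^{-R}\|\phi\|^2,\qquad C_{i+1}=q^{-1/4}C_i+8s_i^2q^{-R}.
\]
We show by induction on $i$ that
\begin{equation}\label{eq:ind}
\mu_{i,j}\le C_iq^j\qquad\text{for all } i\ge-R-1,\ j\in\mathbb Z .
\end{equation}
For $j\le R$ this follows from $\mu_{i,j}\le\|\phi\|^2$. For $i=-R-1$ and $j>R$, the $\sigma$-algebra $\cF_{i,j}$ is independent of $\phi$, so $\mu_{i,j}=0$.

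Suppose now that \eqref{eq:ind} holds for $i$, and let $j>R$. Then $i+j\ge0$ and \eqref{eq:walk} applies. Its first two terms are at most $C_iq^j$ times
\[
1-p+\frac{p(1-q^2)}{q(1-q)}=1+\frac pq\le1+\frac{1-\theta}8\le\theta^{-1/8}=q^{-1/4}.
\]
Its last term is at most $8s_i^2q^{-R}q^j$, because $s_i=0$ unless $|i|\le R$. This proves \eqref{eq:ind}.

Since $q\ge2^{-1/2}$, we obtain $\mu_{i,j}\le C_\phi\,q^{\,j-i/4}$ for $i\ge-R-1$. The same bound holds for $i<-R-1$ and $i+j\ge0$, where $\mu_{i,j}=0$. Finally, $\psi_{i,j}$ is $\cF_{i+R+1,j-R-1}$-measurable, so for $i+j\ge0$
\[
\Cov(\phi,\psi_{i,j})^2\le\|\psi\|^2\mu_{i+R+1,j-R-1}\le C_{\phi,\psi}\,q^{\,j-i/4}.
\]
If $j\ge i$, then $j-\frac i4=\frac38(i+j)+\frac58(j-i)\ge\frac38(i+j)$, and the theorem follows.
\end{proof}

\subsection{A stable spectral gap}
A $C^1$ diffeomorphism $h$ of $M$ acts on $M\times M$ by $\hat h=h\times h$, and on $TM$ by $\hat h=Dh$. We give $TM$ the product of $m$ and the fibre volume, for a metric with volume $m$. In both cases
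\[
U_hF=(F\circ\hat h)\,(\operatorname{Jac}\hat h)^{1/2}
\]
is unitary on $L^2$, and $U_hU_g=U_{g\circ h}$. Let $\mathcal H$ denote either $L^2_0(M\times M)$ or $L^2(TM)$.

Mixing of the two-point motion is a standard tool for random maps; see \cite{DKK,BCG,DD}. We need a version that is stable under $C^1$ perturbations which do not preserve volume. The proof combines Furstenberg's obstruction to invariant measures \cite{Fu} with Krener's maximal rank argument \cite{Kr}.

\begin{lemma}\label{lem:gap}
(Spectral gap) Let $P$ be a closed manifold with a smooth positive probability density $dt$. Let $(h_t)_{t\in P}$ be a smooth family of diffeomorphisms preserving $m$. Suppose that the set
\[
\mathcal X=\{\partial_th_t\cdot v:\ h_t={\rm id},\ v\in T_tP\}
\]
is generating. Then there are $c>0$ and a neighbourhood of $h$ in $C^1(P\times M,M)$ such that every family $(g_t)$ in it satisfies
\[
\int_P\|U_{g_t}F-F\|^2\,dt\ge c\|F\|^2,\qquad F\in\mathcal H .
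\]
\end{lemma}
\begin{proof}
\emph{Step 1. No probability measure $\nu$ on the bundle $\mathbb SM$ of tangent directions is invariant under all $h_t$.}
Such a measure would be annihilated by the lifts to $\mathbb SM$ of the fields in $\mathcal X$. Lifting is continuous and preserves brackets, so $\nu$ would be annihilated by the lifts of all Hamiltonian fields. These span every tangent space of $\mathbb SM$, since a Hamiltonian can have any $2$-jet and the linear symplectic group is transitive on directions.

In local coordinates we therefore have $\partial_r\nu=c_r\nu$ for all $r$, with smooth $c_r$. As $\mathbb SM$ is connected, $\nu$ is a smooth positive density. Take a Hamiltonian equal to $x_1p_1$ near the origin of a Darboux chart. Its lift vanishes at the direction $\partial_{x_1}$ over the origin, and has divergence $-\dim M$ there. So it preserves no smooth positive density, a contradiction.

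Suppose now that the lemma is false. Then there are families $g^n\to h$ in $C^1$ and unit vectors $F_n\in\mathcal H$ with
\begin{equation}\label{eq:almost}
\int_P\|U_{g^n_t}F_n-F_n\|^2\,dt\to0 .
\end{equation}
After passing to a subsequence, the integrand tends to zero for almost every $t$.

\emph{Step 2. The case $\mathcal H=L^2(TM)$.}
Let $\nu_n$ be the image of the measure $F_n^2$ on $\mathbb SM$. For $u\in C(\mathbb SM)$ and any $g$, a change of variables gives
\begin{equation}\label{eq:meas}
\Big|\int u\circ\hat g\,d\nu_n-\int u\,d\nu_n\Big|\le2\|u\|_\infty\|U_gF_n-F_n\|.
\end{equation}
So a weak limit of $\nu_n$ is invariant under almost every $h_t$, and by continuity under every $h_t$. This contradicts Step 1.

\emph{Step 3. If $\mathcal H=L^2_0(M\times M)$, then $F_n\to0$ locally in $L^2$ off the diagonal $\Delta$.}
Any weak limit $F$ of $F_n$ satisfies $U_{h_t}F=F$ for all $t$. As a distribution, it is annihilated by $X\oplus X$ for all $X\in\mathcal X$, and hence for all Hamiltonian $X$. These fields span the tangent spaces of the connected manifold $(M\times M)\setminus\Delta$. Thus $F$ is constant, and so $F=0$. It follows that $F_n\rightharpoonup0$.

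Fix $z_0\notin\Delta$. For $\mathbf t\in P^N$ write $h_{\mathbf t}=h_{t_1}\circ\dots\circ h_{t_N}$, and define $g^n_{\mathbf t}$ in the same way. Choose $N$ and $\mathbf t_0$ so that the rank of $\mathbf t\mapsto\hat h_{\mathbf t}(z_0)$ at $\mathbf t_0$ is as large as possible. By the constant rank theorem, a small neighbourhood of $\mathbf t_0$ is mapped onto a submanifold $\Sigma$. Composing with one more factor $h_t$ cannot raise the rank, so $X\oplus X$ is tangent to $\Sigma$ for all $X\in\mathcal X$. Tangency passes to brackets and limits. Hence $\Sigma$ is open, and the map is a submersion at $\mathbf t_0$.

Let $\chi\ge0$ be a bump function of integral one, supported near $\mathbf t_0$. For $z$ in a small neighbourhood $W$ of $z_0$ and for large $n$, we may use $\hat g^n_{\mathbf t}(z)$ in place of $2\dim M$ of the coordinates of $\mathbf t$. This gives
\[
G_n(z):=\int\chi(\mathbf t)\,(U_{g^n_{\mathbf t}}F_n)(z)\,d\mathbf t=\int k_n(z,z')F_n(z')\,dz',\qquad z\in W.
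\]
The kernels $k_n$ are bounded and converge uniformly, because $g^n\to h$ in $C^1$. Since $F_n\rightharpoonup0$, we get $G_n\to0$ in $L^2(W)$. On the other hand, unitarity gives
\[
\|U_{g^n_{\mathbf t}}F_n-F_n\|\le\sum_{r=1}^N\|U_{g^n_{t_r}}F_n-F_n\|,
\]
so $\|G_n-F_n\|\to0$ by \eqref{eq:almost}. Thus $F_n\to0$ in $L^2(W)$.

\emph{Step 4.}
Compactify $(M\times M)\setminus\Delta$ by adding $\mathbb SM$: a pair of merging points converges to its limiting direction. For a $C^1$ diffeomorphism $g$, the map $g\times g$ extends continuously by $Dg$, and the extension depends continuously on $g\in C^1$. The measures $\nu_n=F_n^2\,dm^{\otimes2}$ satisfy \eqref{eq:meas} on this compact space. So any weak limit is invariant under all $h_t$. By Step 3 it is carried by $\mathbb SM$, which contradicts Step 1.
\end{proof}

We apply the lemma to the families $f_w^{-1}\circ f_{w'}$, with $w,w'$ distributed according to $m^{\otimes\ell}$. The resulting estimate has the form
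\begin{equation}\label{eq:poin}
\iint\|U_{f_w^{-1}\circ f_{w'}}F-F\|^2\,dw\,dw'\ge\kappa\|F\|^2,\qquad F\in\mathcal H,
\end{equation}
with $0<\kappa\le1$. Put $V=\int U_{f_w}^{-1}\,dw$. The left side of \eqref{eq:poin} equals $2\|F\|^2-2\|VF\|^2$. Hence \eqref{eq:poin} implies
\begin{equation}\label{eq:V}
\|VF\|\le(1-\kappa/4)\|F\|,\qquad F\in\mathcal H .
\end{equation}

\begin{lemma}\label{lem:close}
(From the gap to mixing) Suppose that a gate and its mirror both satisfy \eqref{eq:poin} on $L^2_0(M\times M)$, and both satisfy
\[
\eta:=\sup_{a,b}|J_b(a)-1|\le\frac{\kappa}{320\,\ell}.
\]
Then the circuit is exponentially mixing with rate $\kappa/(200\ell)$, and $C_{\phi,\psi}$ in \eqref{eq:mix} depends only on $\phi$ and $\psi$.
\end{lemma}
\begin{proof}
Let $J_w$ be the Jacobian of $f_w$. The transfer operator of $f_w\times f_w$ is multiplication by $(J_w\otimes J_w)^{-1/2}$ followed by $U_{f_w}^{-1}$. Therefore
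\[
\|\cT\|\le(1-\eta)^{-1},\qquad \|\cT^\ell-V\|\le(1-\eta)^{-\ell}-1\le\kappa/8 .
\]
Define $\theta$ by $\theta^{2\ell}=1-\kappa/8$. By \eqref{eq:V}, $\|\cT^\ell\|_{L^2_0}\le\theta^{2\ell}$, and so
\[
\|\cT^n\|_{L_0^2}\le(1-\eta)^{-\ell}\theta^{2n-2\ell}\le4\theta^{2n}.
\]
Moreover $1-\theta\ge\kappa/(16\ell)$ and $\delta\le2\eta\le(1-\theta)/10$. Thus \eqref{eq:crit} holds.

Theorem~\ref{thm:crit} now gives \eqref{eq:mix} for $i+j\ge0$ and $j\ge i$, since $3/512>1/200$. The mirror gate gives the case $j\le i$. For $i+j<0$ we use $\Cov(\phi,\psi_{i,j})=\Cov(\psi,\phi_{-i,-j})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Condition (A) persists when $\ell$ is increased, so we use one $\ell$ for $\Phi_0$ and its mirror. For $\Phi_0$, consider the family $h_{w,w'}=f_w^{-1}\circ f_{w'}$. It preserves $m$ and is the identity at $w=w'$. Its derivatives in $w'$ there are the fields in (A), so Lemma~\ref{lem:gap} applies.

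If $\Phi$ is $C^1$-close to $\Phi_0$, its maps $f_b$ are diffeomorphisms and the corresponding family is $C^1$-close to $h$. Hence \eqref{eq:poin} holds with a fixed $\kappa$. Since $\Phi_0$ is dual, $\eta\to0$ as $\Phi\to\Phi_0$. The same is true for the mirror gate, and Lemma~\ref{lem:close} completes the proof.
\end{proof}

\section{Mixing and entropy for weakly coupled circuits}
We now consider \eqref{eq:weak}. The role of (A) is played by the condition
\[
{\rm(B)}\qquad
\begin{gathered}
\text{for some $\ell$, the Hamiltonian fields of the functions}\\
\big(H(\cdot,b)-H(\cdot,b')\big)\circ S^k,\quad b,b'\in M,\ 0\le k<\ell,\quad\text{are generating.}
\end{gathered}
\]
Let $(X^a,X^b)$ be the two components of the Hamiltonian field of $H$. The derivatives $\partial_bX^a:T_bM\to T_aM$ and $\partial_aX^b:T_aM\to T_bM$ are intrinsic, and we put
\[
D_H=\operatorname{tr}\big(\partial_bX^a\,\partial_aX^b\big).
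\]
This function is unchanged on passing to the mirror gate, apart from the order of its arguments. It vanishes for an interaction that depends only on positions.

\subsection{Exponential mixing at rate $\eps^2$}

\begin{theorem}\label{thm:weak}
Suppose that $(S_0,\widetilde S_0,H_0)$ and its mirror satisfy (B), and that $D_{H_0}\equiv0$. Then there are $c,\eps_0>0$ and a $C^\infty$ neighbourhood $\mathcal U$ of this triple with the following property. For all $(S,\widetilde S,H)\in\mathcal U$, all $0<\eps\le\eps_0$ and all local observables $\phi,\psi$,
\[
|\Cov(\phi,\psi_{i,j})|\le C_{\phi,\psi}\,e^{-c\eps^2|i+j|},\qquad(i,j)\in\mathbb Z^2,
\]
where $C_{\phi,\psi}$ depends only on $\phi$ and $\psi$.
\end{theorem}

The proof needs the dependence of $\kappa$ and $\eta$ on $\eps$. For small $\eps$ all $f_b$ are diffeomorphisms.

\begin{lemma}\label{lem:weakgap}
(Size of the gap) If $(S_0,H_0)$ satisfies (B), then there is $c_1>0$ such that \eqref{eq:poin} holds with $\kappa=c_1\eps^2$, for all $(S,H)$ near $(S_0,H_0)$ and all small $\eps>0$. This is true for both choices of $\mathcal H$.
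\end{lemma}
\begin{proof}
We have $f_b=S\circ({\rm id}+\eps X_{H(\cdot,b)}+O(\eps^2))$ in charts, where $X_G$ is the Hamiltonian field of $G$. Moving all factors $S$ to the left gives
\[
f_w=S^\ell\circ\big({\rm id}+\eps Y_w+O(\eps^2)\big),\qquad Y_w=\sum_{k=0}^{\ell-1}X_{H(\cdot,b_{k+1})\circ S^k}.
\]
Hence $f_w^{-1}\circ f_{w'}={\rm id}+\eps(Y_{w'}-Y_w)+O(\eps^2)$. The remainder is uniform in $C^2$, jointly in the point and in $(w,w')$.

Let $N=\lfloor1/\eps\rfloor$, and let $(\eps,S,H)\to(0,S_0,H_0)$. By the convergence of one-step methods for ordinary differential equations, the family $(f_w^{-1}\circ f_{w'})^N$ tends in $C^1$ to the time-one flow $h_{w,w'}$ of $Y^0_{w'}-Y^0_w$. Here $Y^0$ is built from $(S_0,H_0)$.

The derivatives of $h$ in $w'$ at $w'=w$ are the fields $\partial_wY^0_w\cdot v$. As $M$ is connected, their closed span contains all differences $Y^0_{w'}-Y^0_w$, and in particular the fields in (B). So Lemma~\ref{lem:gap} applies to $(f_w^{-1}\circ f_{w'})^N$. The inequality $\|U_{g^N}F-F\|\le N\|U_gF-F\|$ now gives \eqref{eq:poin} with $\kappa=c_1\eps^2$.
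\end{proof}

\begin{lemma}\label{lem:jac}
(Size of the defect) Locally uniformly in $H$,
\[
J_b(a)=1+\tfrac12\eps^2D_H(a,b)+O(\eps^3).
\]
\end{lemma}
\begin{proof}
The map $S$ preserves $m$. In Darboux charts, let $Z_{aa}(t)$ and $Z_{ba}(t)$ be the derivatives with respect to $a$ of the two components of $\Gamma^t_H$. Then
\[
Z_{aa}'=\partial_aX^a\,Z_{aa}+\partial_bX^a\,Z_{ba},\qquad Z_{ba}=t\,\partial_aX^b+O(t^2).
\]
Since $\operatorname{tr}\partial_aX^a=0$, we get $\frac d{dt}\log\det Z_{aa}=tD_H+O(t^2)$. Integration from $0$ to $\eps$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
By Lemma~\ref{lem:weakgap}, the gate and its mirror satisfy \eqref{eq:poin} with $\kappa=c_1\eps^2$ and a common $\ell$. By Lemma~\ref{lem:jac}, both satisfy
\[
\eta\le\eps^2\big(\|D_H\|_\infty+C\eps\big).
\]
As $D_{H_0}=0$, we can shrink $\mathcal U$ and $\eps_0$ so that $\eta\le c_1\eps^2/(320\ell)$. Lemma~\ref{lem:close} then applies.
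\end{proof}

\subsection{Positive entropy for generic interactions}
The \emph{space-time entropy} $h_{\rm st}$ is the Kolmogorov--Sinai entropy of the $\mathbb Z^2$-action:
\[
h_{\rm st}=\sup_\zeta\lim_{n\to\infty}\frac1{n^2}\Ent\Big(\bigvee_{0\le i,j<n}\zeta_{i,j}\Big).
\]
Here $\zeta$ runs over finite partitions of the probability space, and $\Ent$ is the Shannon entropy. For its positivity no smallness of $D_H$ is needed.

\begin{theorem}\label{thm:entropy}
If $(S_0,H_0)$ satisfies (B), then there are $c,\eps_0>0$ such that
\[
h_{\rm st}\ge c\eps^2,\qquad0<\eps\le\eps_0,
\]
for all $(S,H)$ near $(S_0,H_0)$ and all $\widetilde S$. Moreover, for any $S$ and $\widetilde S$, a bound of this form holds for every $H$ in an open and dense subset of $C^\infty(M\times M)$.
\end{theorem}

We use Pesin's formula for random maps \cite{LY}, \cite[Chapter IV]{LQ}. Let $F_1,F_2,\dots$ be independent, identically distributed diffeomorphisms of $M$, bounded in $C^2$ together with their inverses. Let $m$ be stationary for them, and put $G_n=F_n\circ\dots\circ F_1$. Then
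\begin{equation}\label{eq:pesin}
\sup_\zeta\lim_{n\to\infty}\frac1n\,\E\Ent_m\Big(\bigvee_{0\le j<n}G_j^{-1}\zeta\Big)=\Lambda^+ .
\end{equation}
Here $\zeta$ runs over finite partitions of $M$, and $\Lambda^+$ is the integrated sum of the positive Lyapunov exponents. By Oseledets' theorem,
\[
\Lambda^+=\lim_{n\to\infty}\frac1n\,\E\int\sum_r\log^+\sigma_r(D_xG_n)\,dm(x),
\]
where the $\sigma_r$ are the singular values. We take $F_j=f_{b_j}$ with $b_j$ independent of law $m$. The measure $m$ is stationary because $\Phi$ preserves $m\otimes m$.

\begin{lemma}\label{lem:ray}
(Entropy of one ray) We have $h_{\rm st}\ge\Lambda^+$.
\end{lemma}
\begin{proof}
Fix a finite partition $\zeta$ of $M$, and record the cells containing $a_{i,j}$ for $0\le i,j<n$. By Lemma~\ref{lem:filt}, the variables $a_{i',j}$ with $i'<i$ and $j\ge0$ are $\cF_{i,0}$-measurable. So are $b_{i,0},b_{i,1},\dots$, which are independent with law $m$. The variable $a_{i,0}$ has law $m$ and is independent of $\cF_{i,0}$.

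The entropy of row $i$ given the earlier rows is at least its entropy given $\cF_{i,0}$. The latter equals $\E\Ent_m(\bigvee_{j<n}G_j^{-1}\zeta)$. Summing over $i$ by the chain rule and using \eqref{eq:pesin} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
We bound $\Lambda^+$ by a spectral gap, as Virtser and Guivarc'h did for random matrices \cite{Vi,Gu}. Let $\beta\in L^2(TM)$ be the indicator function of the unit ball bundle, and let $n=k\ell$. Lemma~\ref{lem:weakgap} and \eqref{eq:V} give
\[
\E\langle U_{G_n}\beta,\beta\rangle=\langle V^k\beta,\beta\rangle\le Ce^{-kc_1\eps^2/4}.
\]
The Jacobian of $DG_n$ on $TM$ is $|\det DG_n|^2$. The set $\{v:|v|\le1,\ |D_xG_nv|\le1\}$ contains an ellipsoid with semi-axes $\min(1,\sigma_r^{-1})$. Hence
\[
\langle U_{G_n}\beta,\beta\rangle\ge C^{-1}\int\exp\Big(\log|\det D_xG_n|-\sum_r\log^+\sigma_r(D_xG_n)\Big)\,dm(x).
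\]
Apply Jensen's inequality, divide by $n$ and use the stationarity of $m$. In the limit,
\[
\Lambda^+\ge\frac{c_1\eps^2}{4\ell}+\iint\log J_b(a)\,dm(a)\,dm(b).
\]
We have $\int(J_b-1)\,dm=0$, and $J_b-1=O(\eps^2)$ by Lemma~\ref{lem:jac}. So the last term is at least $-C\eps^4$. Together with Lemma~\ref{lem:ray}, this proves the first assertion.

For the second it suffices to show that (B) holds with $\ell=1$ for a dense set of $H$. Truncate the eigenfunction expansion $H=\sum c_{rs}\,e_r\otimes e_s$ to $0\le r,s\le N$. Perturb it so that the matrix $(c_{rs})_{1\le r,s\le N}$ is invertible. Then add $\sum_{r>N}\alpha_r\,e_r\otimes e_r$, with nonzero, small and rapidly decreasing $\alpha_r$. The resulting Hamiltonians are dense.

For such a Hamiltonian and $s\ge1$, the function
\[
\int\big(H(\cdot,b)-H(\cdot,b')\big)e_s(b)\,dm(b)=\sum_rc_{rs}e_r
\]
lies in the closed span of the differences in (B). Modulo constants, that span therefore contains every $e_r$, and (B) holds.
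\end{proof}

\section{Application to coupled standard maps}
Let $M=(\mathbb R/2\pi\mathbb Z)^2$, with coordinates $(x,p)$, and put
\begin{equation}\label{eq:std}
S_K(x,p)=(x+p+K\sin x,\ p+K\sin x),\qquad H_0=\cos(x_a-x_b).
\end{equation}
Up to a reflection and a scaling of the variables, the gate $(S_K\times S_{\widetilde K})\circ\Gamma^\eps_{H_0}$ is the model of \cite{La}.

\begin{corollary}\label{cor:std}
Let $K,\widetilde K$ be arbitrary real numbers.
\begin{enumerate}
\item[(i)] For every $\eps\ne0$, all gates sufficiently $C^1$-close to $(S_K\times S_{\widetilde K})\circ\Gamma^\eps_{H_0}$ are exponentially mixing.
\item[(ii)] There is $c>0$ such that, for all $H$ near $H_0$ in $C^\infty$ and all small $\eps>0$, the gate $(S_K\times S_{\widetilde K})\circ\Gamma^\eps_H$ is exponentially mixing with rate $c\eps^2$ and has $h_{\rm st}\ge c\eps^2$.
\end{enumerate}
\end{corollary}
\begin{proof}
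For $H_0$ we have $f_b(x,p)=S_K(x,p+\eps\sin(x-x_b))$. The mirror map has the same form, so the gate is dual. Also $D_{H_0}=0$.

Let $y=x+p+v(x)$ with $v$ smooth and periodic. Then $(x,y)$ are canonical coordinates on $M$. We claim that the Hamiltonian fields of $\cos x,\sin x,\cos y,\sin y$ are generating. Complexify, and write $\mathbf e_{r,s}=e^{\mathrm i(rx+sy)}$. Then
\[
\{\mathbf e_{r,s},\mathbf e_{r',s'}\}=-(rs'-r's)\,\mathbf e_{r+r',s+s'} .
\]
Brackets with $\mathbf e_{0,\pm1}$ produce all $\mathbf e_{1,s}$ from $\mathbf e_{1,0}$. Brackets with $\mathbf e_{\pm1,0}$ then give all $\mathbf e_{r,s}$ with $s\ne0$. Finally, $\mathbf e_{r,0}$ with $r\neq0$ is obtained from $\mathbf e_{r,1}$ and $\mathbf e_{0,-1}$. Trigonometric polynomials are dense, so the claim follows.

For $\ell=2$, the functions in (B) span these four functions, with $v=K\sin x$. So (ii) follows from Theorems~\ref{thm:weak} and \ref{thm:entropy}.

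For (A) with $\ell=2$, differentiate $f_w$ with respect to $x_{b_1}$ and $x_{b_2}$. This gives the Hamiltonian fields of $\eps\sin(x-x_{b_1})$ and $\eps\sin(y-x_{b_2})$, where now $v=K\sin x+\eps\sin(x-x_{b_1})$. Letting $x_{b_1}$ vary in the first, and fixing it in the second, we obtain the same four functions. So (i) follows from Theorem~\ref{thm:stable}.
\end{proof}

A real-analytic example is $H=\cos(x_a-x_b)+\lambda\cos(p_a-p_b)$ with small $\lambda\neq0$. Here $D_H=-2\lambda\cos(x_a-x_b)\cos(p_a-p_b)$, so by Lemma~\ref{lem:jac} the gate is not dual for small $\eps>0$. Corollary~\ref{cor:std} covers it for all such $\eps$.

The order $\eps^2$ of the mixing rate cannot be improved. For $K=0$ and $H=H_0$, the momentum $p_n$ of a right-mover receives the kicks $\eps\sin(x-x_b)$, with independent uniform $x_b$. As observed in \cite{La}, this gives
\[
\E\,e^{\mathrm i(p_n-p_0)}=\mathrm J_0(\eps)^n=e^{-(\eps^2/4+O(\eps^4))n},
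\]
where $\mathrm J_0$ is the Bessel function.

The infinite volume is also essential. For $K=\widetilde K=0$ and $\eps=0$, an iterate of the dynamics on a finite ring is a product of integrable twist maps. By the KAM theorem, a ring of any fixed length is not ergodic when $\eps$ is small enough. The infinite system, in contrast, is exponentially mixing for every small $\eps>0$.

\section{Conclusions}
Under a bracket condition, exponential space-time mixing of a dual-symplectic circuit survives all $C^1$-small volume-preserving perturbations of the gate. At weak coupling, an open set of interactions mixes at the sharp rate $\eps^2$, and an open and dense set has space-time entropy at least $c\eps^2$. For coupled standard maps this gives open sets of exponentially mixing Hamiltonian lattices that accumulate at an integrable system.

Two questions are not settled here. The first is mixing for a dense set of weak interactions, since our proof needs $D_H$ to be small. The second is stability when the light-ray maps are isometries, or when the gate is a quantum gate on a finite-dimensional space. In those cases the two-point motion has no spectral gap of the kind required in \eqref{eq:crit}.

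\begin{thebibliography}{99}
\small
\bibitem{BKP} B. Bertini, P. Kos and T. Prosen, Exact correlation functions for dual-unitary lattice models in $1+1$ dimensions, Phys. Rev. Lett. 123 (2019), 210601.
\bibitem{BCG} A. Blumenthal, M. Coti Zelati and R. S. Gvalani, Exponential mixing for random dynamical systems and an example of Pierrehumbert, arXiv:2204.13651.
\bibitem{BFG} F. Bonetto, P. Falco and A. Giuliani, Analyticity of the SRB measure of a lattice of coupled Anosov diffeomorphisms of the torus, arXiv:math-ph/0312032.
\bibitem{BK} J. Bricmont and A. Kupiainen, Infinite dimensional SRB measures, Physica D 103 (1997), 18--33.
\bibitem{BS} L. A. Bunimovich and Ya. G. Sinai, Spacetime chaos in coupled map lattices, Nonlinearity 1 (1988), 491--516.
\bibitem{CDKP} A. Christopoulos, A. De Luca, D. L. Kovrizhin and T. Prosen, Dual symplectic classical circuits: an exactly solvable model of many-body chaos, arXiv:2307.01786.
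\bibitem{DD} J. DeWitt and D. Dolgopyat, Conservative coexpanding on average diffeomorphisms, arXiv:2503.06855.
\bibitem{DKK} D. Dolgopyat, V. Kaloshin and L. Koralov, Sample path properties of the stochastic flows, Ann. Probab. 32 (2004), 1--27.
\bibitem{Fu} H. Furstenberg, Noncommuting random products, Trans. Amer. Math. Soc. 108 (1963), 377--428.
\bibitem{Go} S. Goldstein, Space-time ergodic properties of systems of infinitely many independent particles, Comm. Math. Phys. 39 (1975), 303--327.
\bibitem{Gu} Y. Guivarc'h, Quelques propri\'et\'es asymptotiques des produits de matrices al\'eatoires, Lecture Notes in Math. 774, Springer, 1980.
\bibitem{KRPS} C. W. von Keyserlingk, T. Rakovszky, F. Pollmann and S. L. Sondhi, Operator hydrodynamics, OTOCs, and entanglement growth in systems without conservation laws, Phys. Rev. X 8 (2018), 021013.
\bibitem{KBP} P. Kos, B. Bertini and T. Prosen, Correlations in perturbed dual-unitary circuits: efficient path-integral formula, Phys. Rev. X 11 (2021), 011022.
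\bibitem{Kr} A. J. Krener, A generalization of Chow's theorem and the bang-bang theorem to nonlinear control problems, SIAM J. Control 12 (1974), 43--52.
\bibitem{La} A. Lakshminarayan, Solvable models of many-body chaos from dual-Koopman circuits, arXiv:2307.04950.
\bibitem{LL} O. E. Lanford and J. L. Lebowitz, Time evolution and ergodic properties of harmonic systems, Lecture Notes in Phys. 38, Springer, 1975.
\bibitem{LP} J. L. Lebowitz and O. Penrose, Modern ergodic theory, Physics Today 26 (1973), no. 2, 23--29.
\bibitem{LY} F. Ledrappier and L.-S. Young, Entropy formula for random transformations, Probab. Theory Related Fields 80 (1988), 217--240.
\bibitem{LQ} P.-D. Liu and M. Qian, Smooth Ergodic Theory of Random Dynamical Systems, Lecture Notes in Math. 1606, Springer, 1995.
\bibitem{MF} M. Malishava and S. Flach, Lyapunov spectrum scaling for classical many-body dynamics close to integrability, Phys. Rev. Lett. 128 (2022), 134102.
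\bibitem{NVH} A. Nahum, S. Vijay and J. Haah, Operator spreading in random unitary circuits, Phys. Rev. X 8 (2018), 021014.
\bibitem{OA} OpenAI, Positive metric entropy for the standard map at large parameters, preprint, 2026, github.com/openai/math.
\bibitem{RMC} M. A. Rampp, R. Moessner and P. W. Claeys, From dual unitarity to generic quantum operator spreading, arXiv:2210.13490.
\bibitem{SC} Ya. G. Sinai and N. I. Chernov, Entropy of a gas of hard spheres with respect to the group of space-time translations, Trudy Sem. Petrovsk. 8 (1982), 218--238.
\bibitem{Vi} A. D. Virtser, On products of random matrices and operators, Theory Probab. Appl. 24 (1979), 367--377.
\end{thebibliography}
\end{document}
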